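# Non-elementary automorphism groups of K3 surfaces are ergodic and have positive Lyapunov exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be any non-elementary group of automorphisms of a K3 or Enriques surface. We prove that the canonical volume is $\Gamma$-ergodic, that random products of elements of $\Gamma$ have a positive Lyapunov exponent almost everywhere, and that the Fatou set of $\Gamma$ is empty. No parabolic element and no genericity or expansion hypothesis is needed. This answers questions of Cantat and Dujardin.

## 1. Introduction

Let $X$ be a K3, Enriques or abelian surface, with its canonical invariant probability measure $\mathrm{vol}$. Let $\Gamma\subset \mathrm{Aut}(X)$ be a countable subgroup. It is *non-elementary* if its image in $\mathrm{GL}(H^2(X,\mathbb Z))$ contains a non-abelian free group. Every non-rational compact complex surface carrying such a group is a blow-up of a projective surface of one of these three types [CD4].

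### Previous results

Cantat and Dujardin ask whether such a group has a dense orbit, and whether it is ergodic. They identify Fatou components as a possible obstruction [CD3, §1.4]. In [CD4, §1] they ask whether a non-elementary volume-preserving group must have even one hyperbolic stationary measure. The known answers need extra hypotheses.

- If $\Gamma$ contains a parabolic element, then $\mathrm{vol}$ is ergodic [C1, CD2] and hyperbolic [CD3]. Hyperbolicity also holds if $\Gamma$ contains a loxodromic classical Kummer example [CD3].
- Uniformly expanding actions are ergodic [DK, CD3]. For groups without parabolic elements, uniform expansion is established in [CD3] near Kummer examples.
- Roda [Ro], building on [CD1] and [BEFR], classifies stationary measures without assuming parabolic elements. She assumes that the measure is hyperbolic, and records hyperbolicity as a conjecture.

For a single automorphism of positive entropy the answers are negative. Cao [Cao] constructs one on a projective K3 surface with a non-empty Fatou set and no dense orbit.

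### New results

**Theorem A.** *Let $X$ be a K3, Enriques or abelian surface and let $\Gamma\subset\mathrm{Aut}(X)$ be non-elementary.*

1. *The measure $\mathrm{vol}$ is $\Gamma$-ergodic. In particular, almost every orbit is dense.*
2. *Let $\nu$ be a probability measure whose support generates $\Gamma$, with $\int\log\|f^{\pm1}\|_{C^1}\,d\nu<\infty$. There is $\chi>0$ such that for almost every $x$ and every non-zero $v\in T_xX$,*
$$\tfrac1n\log|D_x(f_{n-1}\cdots f_0)v|\longrightarrow\chi\qquad\text{for }\nu^{\mathbb N}\text{-almost every }(f_n).$$
3. *The group $\Gamma$ is not equicontinuous on any non-empty open set.*

So $\mathrm{vol}$ is always a hyperbolic stationary measure. By Pesin's formula [LY], its fibre entropy is $2\chi>0$. The main step is the following.

**Theorem B.** *Under the same hypotheses, there is no $\Gamma$-invariant set $A$ of positive volume carrying a measurable $\Gamma$-equivariant family $(m_x)_{x\in A}$ of probability measures on the lines $\mathbb P(T_xX)$.*

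We do not treat singular invariant measures, whose classification remains open.

### Method

A family as in Theorem B forces the exponent to vanish. A pigeonhole argument in the spirit of Hurtado [Hu] then gives non-commuting elements that are close to the identity on a ball. Their iterated commutators tend to the identity, as in Ghys [Gh]; this mechanism is used on surfaces in [FT, RR].

The difficulty is that these commutators might degenerate too quickly to have useful limits. In §§4–6 we control this degeneration and prove a dichotomy. Either $\Gamma$ moves almost every point of the ball in all four real directions at all small scales, or its local closure contains a three-dimensional simple Lie algebra. In the first case every measurable invariant structure is smooth, and we exclude the possible structures one by one. We exclude the second case by applying the maximum principle to a moment map. Ergodicity follows from a global Hopf argument.

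## 2. Conventions and standard estimates

It suffices to prove Theorem B and ergodicity for a non-elementary subgroup, and we may lift from an Enriques surface to its K3 cover. A non-elementary group contains a non-abelian free group whose non-trivial elements are loxodromic, and commutators preserve the holomorphic 2-form. So until §10.2 we assume:

> $\Gamma$ is free of rank two, its non-trivial elements are loxodromic, and it preserves a holomorphic symplectic form $\Omega$.

We use charts in which $\Omega=dz_1\wedge dz_2$, rescaling $\Omega$ when convenient. We write $B_r$ for the ball of radius $r$ about $0$, $V_g=g-\mathrm{id}$, and $u^g=g^{-1}ug$. A map $g$ is *$\delta$-small* on a set if $|V_g|\le\delta$ there.

For divergence-free fields, $\Omega(Y,Y')$ is a Hamiltonian of $\pm[Y,Y']$. So $Y$ and $Y'$ commute exactly when $\Omega(Y,Y')$ is constant.

Consider maps that are $c\rho$-small on a ball, with $\rho\le1$ and $c$ a small constant. A fixed word in them is defined on the ball shrunk by $\rho$, and depends holomorphically on their displacements in the supremum norm. Cauchy's estimates give, on the smaller ball,
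$$\begin{aligned}
V_{[a,b]}&=\pm[V_a,V_b]+O\big(\rho^{-2}\|V_a\|\|V_b\|(\|V_a\|+\|V_b\|)\big),\\
V_{a^g}&=g^*V_a+O(\rho^{-1}\|V_a\|^2),\\
[a,a^g]-[b,b^h]&=O\big(\rho^{-2}(\delta\|a-b\|+\delta^2\|g-h\|)\big)\quad\text{if }a,b\text{ are }\delta\text{-small}.
\end{aligned}\tag{2.1}$$

**Lemma 2.1.** *Let $F$ be holomorphic on $B_{3/2}\times B_{3/2}$, with $|F|\le1$ and $\sup_{B_{5/4}\times B_{5/4}}|F|\ge e^{-N}$, where $N\geq1$. Suppose that $F(z):=F(z,\bar z)$ is real.*

*(a) The set $\{z\in B_1:|F(z)|<e^{-tN}\}$ has measure at most $Ce^{-ct}$.*

*(b) For $z\in B_1$ outside a set of measure $C(N^4r+e^{-cN})$, the function $|F|$ varies by a factor at most $2$ on $B(z,r)$.*

*Proof.* Part (a) is the Remez inequality for analytic functions [Br].

For (b) we may assume that $N$ is large and $r\le N^{-4}$. Discard the set where $|F|<e^{-N^2}$. Approximate $F$ within $e^{-2N^2}$ by a Taylor polynomial $P$ of degree $O(N^2)$. Discard the $r$-neighbourhoods of the level sets $P=\pm(1.1)^{-k}$, for $-1\le k\le CN^2$. By [Wo], the $r$-neighbourhood of a real hypersurface of degree $d$ has measure $O(dr)$ in a fixed ball. The remaining points have the required property. ∎

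## 3. Elements close to the identity

Fix a sufficiently small absolute constant $\delta_0$. A *commutator ball* is the ball $B_1$ of a chart in which two non-commuting elements of $\Gamma$ are $\delta_0$-small on $B_4$.

**Lemma 3.1.** *Let $\hat\mu$ be a finite $\Gamma$-invariant measure on $\mathbb P(TX)$, with projection $\mu$. Then $\mu$-almost every point is the centre of arbitrarily small commutator balls. This remains true with any smaller value of $\delta_0$.*

*Proof.* Let $\nu$ be uniform on the free generators and their inverses, and write $f^n_\omega$ for the random products. By symmetry, $\log(|Df\,v|/|v|)$ has $\nu\times\hat\mu$-integral zero over every invariant set. The random ergodic theorem gives $\frac1n\log|Df^n_\omega v|\to0$ almost surely. The two Lyapunov exponents are opposite, so both vanish.

Put $\varepsilon=10^{-3}$ and fix a $\mu$-typical point $x$. For large $n$, with probability at least $1/2$, the matrices $P_k=D_xf^k_\omega$ satisfy $\|P_k^{\pm1}\|\le e^{\varepsilon n}$ for all $k\le n$. In a fixed finite atlas write
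$$f^k_\omega(x+w)=f^k_\omega(x)+P_kw_k.$$
Then $w_{k+1}=w_k+O(e^{3\varepsilon n}|w_k|^2)$. So $w_n=w+o(r)$ for $|w|\le r:=e^{-4\varepsilon n}$.

Sort these elements $f^n_\omega$ by the value of $f^n_\omega(x)$, to precision $e^{-6\varepsilon n}$, and by $P_n$, to precision $e^{-2\varepsilon n}$. There are $O(e^{48\varepsilon n})$ classes. If $g_0$ and $g$ are in the same class, then $g_0^{-1}g$ is $o(r)$-small on $B(x,r/2)$.

By Kesten's bound, each element has probability at most $(\sqrt3/2)^n$. So some class contains exponentially many elements. The corresponding $g_0^{-1}g$ have length at most $2n$. They cannot all commute, since abelian subgroups of $\Gamma$ are cyclic. ∎

Fix a commutator ball. For a finite set $T\subset\Gamma$ of maps sending $B_1$ into the chart, put
$$\ell(T)=-\log\max_{u\in T}\sup_{B_1}|V_u|.$$

**Lemma 3.2.** *If such a map $u\ne1$ has word length $n$, then $\ell(u)\le\exp\exp(Cn)$.*

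*Proof.* The Lipschitz constant of $u$ on $X$ is at most $e^{Cn}$. Let $\eta(y)$ be the supremum of $d(uz,z)$ on the ball of radius $\rho=e^{-C'n}$ about $y$, with $C'$ large. The three-circles theorem gives $\eta(y')\le C\eta(y)^\theta$ when $d(y,y')\le\rho$, for a fixed $\theta\in(0,1)$. Chaining balls gives
$$\sup_X d(uz,z)\le C\exp\big(-\theta^{C/\rho}\ell(u)\big).$$
The left side is bounded below, because $u$ is not homotopic to the identity. ∎

## 4. Calculus modulo negligible errors

Fix a free ultrafilter on $\mathbb N$ and a sequence $\lambda=\lambda_n\to\infty$. All objects in this section are sequences indexed by $n$. An assertion holds if it holds for a set of $n$ in the ultrafilter.

A number $c$ is *moderate* if $|c|\le\exp(\lambda^{1+\varepsilon})$ for every $\varepsilon>0$. It is *negligible* if $|c|\le\exp(-\lambda^{1+\varepsilon})$ for some $\varepsilon>0$. Moderate numbers modulo negligible ones form an algebraically closed field $\mathbb K$, with real subfield $\Bbbk$. If $M\geq 1$ is moderate, then so is $M^{(\log\lambda)^C}$.

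A radius is *admissible* if it is at least $\lambda^{-C}$ for some constant $C$. Let $\mathcal O_x$ be the ring of germs of holomorphic functions with moderate supremum on an admissible ball about $x$, modulo those that are negligible on such a ball. It is stable under differentiation.

By the three-circles theorem, a moderate function on a ball that is negligible on an admissible sub-ball of the interior is negligible on every concentric ball of fixed smaller proportion. Indeed, only a factor $\log\lambda$ is lost in the exponent. So identities can be tested near any convenient interior point.

A function or vector field is *flat at $x$* if its norm varies by a factor at most $2$ on an admissible ball about $x$. By Lemma 2.1(b), a non-zero element is flat at most nearby points. A non-zero flat function is invertible, so $\mathcal O_x$ is an integral domain.

A map is *tiny* if it is $\lambda^{-K}$-small on an admissible ball for every $K$. Tiny maps modulo negligible differences form a group acting on $\mathcal O_x$. Equalities below are modulo negligible errors unless we call them exact.

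### 4.1. Logarithms

The next lemma is a form of Neishtadt's interpolation of a near-identity map by a flow [Ne]. It holds in any dimension.

**Lemma 4.1.** *To each tiny $g$ one can attach a vector field $\log g$ with the following properties.*

*(a) It determines $g$, and $\log(g^h)=h^*\log g$.*

*(b) A tensor is fixed by $g^*$ if and only if its Lie derivative along $\log g$ vanishes. In particular, $g$ and $h$ commute if and only if their logarithms do.*

*(c) A finite-dimensional $\Bbbk$-space of vector fields is $g^*$-invariant if and only if it is $\mathrm{ad}\log g$-invariant. On such a space, $g^*$ is a polynomial in $\mathrm{ad}\log g$.*

*(d) Suppose the logarithms of the generators of a group $G$ lie in a finite-dimensional space on which $G$ acts through a solvable group. Then $G$ is solvable. This applies if they generate a finite-dimensional solvable Lie algebra.*

*Proof.* Put $P=g^*-1$, and let $m$ be an integer between $\lambda^2$ and a fixed power of $\lambda$. Cauchy's estimates on nested balls give $\|P^k\|\le\lambda^{-k}$ for $k\le m^2$, with any prescribed admissible loss of radius. Put
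$$L=\sum_{k=1}^m(-1)^{k-1}P^k/k.$$
Formal power series identities whose coefficients grow at most exponentially therefore hold, after truncation, with negligible error.

It follows that $L$ is independent of $m$ and of the representative of $g$, and that $\exp L=g^*$. Since $1+P$ is multiplicative, $L$ obeys the Leibniz rule. It commutes with $d$ and with contractions. By Taylor's formula, $L$ is the Lie derivative along the field $\log g:=L(z)$. This proves (a) and (b). In (a), $h$ may also be any uniformly bi-Lipschitz holomorphic change of coordinates.

For (c), suppose that $Q\in\{P,L\}$ preserves the space, with matrix $M$. Evaluating an eigenvector at a point where it is flat shows that the eigenvalues of $M$ have modulus at most $1/4$. Triangularizing, we see that $\|M^k\|$ is bounded by $2^{-k}$ times a fixed moderate number. Telescoping then shows that $Q^k$ acts as $M^k$ for $k\le m$, with uniformly negligible error. Each of $P$ and $L$ is a series in the other, which gives (c).

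In (d), the kernel of the action is central by (a). The last assertion follows from (c) and Lie's theorem. ∎

### 4.2. Groups normalizing an abelian algebra

Let $G$ be generated by a finite set $T$ of tiny symplectic maps.

**Lemma 4.2.** *Let $Y\neq0$ be divergence-free and flat at $x$. Suppose that $Y$ commutes with $g^*Y$ for every word $g$ of length at most $3$. Then there are uniformly bi-Lipschitz symplectic coordinates $(\xi,\eta)$ on an admissible ball about $x$, with $d\xi=\iota_Y\Omega/|Y(x)|$, in which one of the following holds.*

- **(Fol)** *Each $g\in T$ is negligibly close to a map of the exact form $\tilde g(\xi,\eta)=(p(\xi),\ \eta/p'(\xi)+q(\xi))$.*
- **(Aff)** *There is a moderate shear $\Psi=(\xi,\eta+k(\xi))$ such that each $g\in T$ is negligibly close to a symplectic map $\tilde g$ for which $\Psi\tilde g\Psi^{-1}$ is exactly affine.*

*Proof.* On a smaller admissible ball, $Y/|Y(x)|$ is nearly constant. Take its Hamiltonian $\xi$ and complete it to flow-box coordinates.

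If $\Omega(Y,g^*Y)=0$ for all $g\in T$, then $\partial_\eta(\xi\circ g)=0$. Since $g$ is symplectic, (Fol) follows.

Otherwise some $Y'=g^*Y$ has $\Omega(Y,Y')$ equal to a non-zero constant. For $h\in T$, the fields $h^*Y$ and $h^*Y'$ commute with $Y$ and $Y'$. They have constant pairings with $Y$ and $Y'$, so they are constant combinations of them. The suitably normalized Hamiltonians of $Y$ and $Y'$ are $\xi$ and $\eta+k(\xi)$, and $h$ acts affinely on these. ∎

Define the *transverse part* $\bar g$ to be $p$ in case (Fol), and the linear part in $\mathrm{SL}_2(\mathbb K)$ in case (Aff). This gives a homomorphism $G\to\bar G$ with abelian kernel. A divergence-free field preserving the structure likewise has a transverse part, which is a one-variable field or an element of $\mathfrak{sl}_2(\mathbb K)$. We need the following observation.

> **(M)** If a non-zero transverse field $\alpha$ commutes with $\bar g^*\alpha$ for every $g\in T$, then $\bar G$ is metabelian.

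Indeed, commuting transverse fields are proportional over $\mathbb K$, so $\bar G$ preserves the line $\mathbb K\alpha$. In $\mathrm{SL}_2$ the stabilizer of such a line is metabelian. In one variable, the commutator subgroup fixes $\alpha$. The logarithms of its elements are therefore multiples of $\alpha$, and so they commute.

Put $S_0(T)=T$ and
$$S_{i+1}(T)=\{[u,u^g]:u\in S_i(T),\ g\text{ a word of length}\le3\text{ in }T^{\pm1}\}.$$

**Lemma 4.3.** *If $S_i(T)=\{1\}$ for some $i$, then the third derived group $G^{(3)}$ is trivial. In particular, $G$ is solvable if and only if $S_3(T)=\{1\}$.*

*Proof.* Assume $G\ne1$, and take $u\ne1$ in the last non-trivial $S_i(T)$. Apply Lemma 4.2 to $Y=\log u$, at a point where it is flat.

If $\bar G\ne1$, take $\bar v\neq1$ in the last non-trivial image $\overline{S_i(T)}$. It commutes with its conjugates by the generators. Apply (M) to $\log\bar v$ in case (Fol), and to the traceless part of $\bar v$ in case (Aff). The latter is non-zero: $\bar v=-1$ would give $v^*Y=-Y$, which is impossible for tiny $v$. So $\bar G$ is metabelian and $G^{(3)}=1$.

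The last assertion follows because $S_i(T)\subset G^{(i)}$. ∎

### 4.3. Algebras of real rank at most three

**Lemma 4.4.** *(a) Let $\mathfrak d$ be a non-solvable Lie algebra over $\Bbbk$ of divergence-free fields on a common admissible ball. Suppose that $\det_{\mathbb R}(Y_1,\dots,Y_4)$ is a negligible function for all $Y_i\in\mathfrak d$. Then $\mathfrak d$ is simple of dimension three.*

*(b) A divergence-free field normalizing a three-dimensional simple algebra of divergence-free fields belongs to that algebra.*

*Proof.* (a) Put $\mathfrak n=\mathbb K\mathfrak d$. Parallel divergence-free fields commute, so there are $Y_1,Y_2\in\mathfrak d$ and a point $y$ with $\Omega(Y_1,Y_2)(y)\ne0$. By Lemma 2.1(a) the complexified determinants vanish. So every $4\times4$ determinant with columns $(Y(z),\overline{Y(y)})$, $Y\in\mathfrak d$, vanishes.

Hence the fields $\sum c_iY_i$ with $c_i\in\mathbb K$, $Y_i\in\mathfrak d$ and $\sum c_i\overline{Y_i(y)}=0$ are pairwise parallel. They form a subspace of codimension at most two in $\mathfrak n$. Choose $Y_0\neq0$ in it, and let $\mathfrak a\subset\mathfrak n$ be the abelian subalgebra of all fields parallel to $Y_0$. The space
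$$F=\{\Omega(Y_0,Y):Y\in\mathfrak n\}\simeq\mathfrak n/\mathfrak a$$
has dimension at most two.

Suppose that $qY_0\in\mathfrak a$, where $q\notin\mathbb K$ lies in the fraction field. Then $Y_0q=0$ and
$$\Omega(Y_0,[qY_0,Y])=q\,Y_0\big(\Omega(Y_0,Y)\big).$$
So $I=Y_0(F)$ satisfies $I+qI\subset F$. If $I\ne0$, then $qI\ne I$, because $\mathbb K$ is algebraically closed. This forces $I=\mathbb K\phi$ and $F=\langle\phi,q\phi\rangle$ for some $\phi$. But then $I=\langle Y_0\phi,qY_0\phi\rangle$ has dimension $0$ or $2$, a contradiction. Thus $I=0$. The displayed formula now shows that $\mathfrak a$ is an ideal, so $\mathfrak n$ is solvable, again a contradiction.

Therefore $\dim\mathfrak a=1$ and $\mathfrak n\simeq\mathfrak{sl}_2(\mathbb K)$. The ideal $\mathfrak d\cap i\mathfrak d$ is not all of $\mathfrak n$, since $Y_1,iY_1,Y_2,iY_2$ have non-zero determinant. So it is zero, and $\dim\mathfrak d=3$.

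(b) Derivations of the algebra $\mathfrak d$ are inner, so we may assume that the field $Y$ centralizes $\mathfrak d$. Then $\Omega(Y,Y'')$ is constant for $Y''\in\mathfrak d$. Hence $\Omega(Y,[Y',Y''])=Y'(\Omega(Y,Y''))=0$. So $Y$ is parallel to every element of $[\mathfrak d,\mathfrak d]=\mathfrak d$, and $Y=0$. ∎

Applied to constant sequences, the lemma also holds for ordinary real Lie algebras of holomorphic fields on a ball.

## 5. Non-solvability at every scale

Fix a commutator ball.

**Proposition 5.1.** *There are sets $T_j\subset\Gamma$, $j\geq0$, each of at most eight elements that are $\delta_0$-small on $B_3$, with the following properties. The elements of $T_{j+1}$ are words of bounded length in $T_j$. The numbers $\lambda_j=\ell(S_3(T_j))$ are finite and satisfy*
$$2\lambda_j\le\ell(T_{j+1})\le\lambda_{j+1}\le\lambda_j^{1+o(1)}.$$

*Proof.* A *successor* of $T$ is a set of at most eight conjugates of one element of $S_6(T)$ by words of length at most $9$. Every element of $S_9(T)$ lies in $\langle T'\rangle^{(3)}$ for some successor $T'$.

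Say that $T$ has *level $i$* if its elements are $\delta_04^{-i}$-small on $B_{3+2^{-i}}$. By (2.1), its successors then have level $i+1$, and the elements of $S_3(T)$ are $1$-small on $B_3$. By the three-circles theorem, a map $u$ that is $1$-small on $B_3$ is $e^{-\ell(u)/3}$-small on $B_2$. Three commutator steps multiply this exponent by $8$, up to an additive constant. So for every successor $T'$,
$$\ell(T)\le\ell(S_3(T)),\qquad 2\ell(S_3(T))\le\ell(T').\tag{5.1}$$

Call a set $T$ of some level *good* if $\lambda:=\ell(S_3(T))$ is finite and $\ell(T)\ge(\log\lambda)^2$.

*There are good sets of arbitrarily high level.* If $T$ generates a non-abelian free group, each non-trivial $u\in\langle T\rangle$ fails to commute with $u^g$ for some $g\in T$. So, starting from the given pair, there is an infinite sequence of successors $T^{(i)}$ generating non-abelian groups. If none of them were good from some point on, (5.1) would give
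$$\ell(T^{(i+1)})\ge\exp\sqrt{\ell(T^{(i)})}.$$
This is tower growth. It contradicts Lemma 3.2, because the word lengths are at most $C^i$.

*For every $\varepsilon>0$, a good set $T$ with $\lambda$ large has a successor $T'$ with $\ell(S_3(T'))\le\lambda^{1+\varepsilon}$.* Otherwise take a sequence of counterexamples with $\lambda\to\infty$ and use §4. The elements of $T$ are tiny, and $S_3(T)\ne\{1\}$ modulo negligible errors. By Lemma 4.3, $S_9(T)\ne\{1\}$. So $\langle T'\rangle^{(3)}\ne1$ for some successor $T'$. By Lemma 4.3 again, $S_3(T')\neq\{1\}$, a contradiction.

For $\varepsilon\leq1$ and $\lambda$ large, this successor is good by (5.1). Start from a good set of high level, and at each step choose a successor minimizing $\ell(S_3(T'))$. ∎

## 6. A local dichotomy

A point $x$ is *mobile* if, in some chart, the following holds for every $K$ and all sufficiently small $r$. There are $\gamma_1,\dots,\gamma_4\in\Gamma$ and $0<s_i\le r^K$ such that the fields $Y_i=V_{\gamma_i}/s_i$ satisfy
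$$|Y_i|\le1\ \text{ on }B(x,r),\qquad|{\det}_{\mathbb R}(Y_1,\dots,Y_4)(x)|\ge r.$$

Let $\mathfrak c_p$ be the set of germs at $p$ of limits of $V_{\gamma_n}/s_n$, where $\gamma_n\in\Gamma$, $s_n\to0^+$, and the convergence is uniform near $p$. It is a real Lie algebra of divergence-free fields: sums come from products of suitable powers, and brackets come from (2.1). It depends $\Gamma$-equivariantly on $p$.

**Proposition 6.1.** *In a commutator ball $B_1$, at least one of the following holds.*

- *Almost every point is mobile.*
- *There is a three-dimensional simple real Lie algebra $\mathfrak s$ of holomorphic fields on $B_1$, with $\mathfrak s\subset\mathfrak c_p$ for all $p\in B_1$.*

*Proof.* Take $T_j$ and $\lambda_j$ from Proposition 5.1.

**Step 1. Typical points.** For $\lambda=\lambda_j$, define three finite subsets of $\Gamma$.

- $\mathcal T_j=\{u^g:u\in T_j,\ g\in\{1\}\cup T_0\cup\dots\cup T_j\}$.
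- $\mathcal S_j$ consists of the elements obtained from an element of some $T_i$, with $\lambda\le\lambda_i\le\lambda^3$, by at most $2\log\lambda$ operations $w\mapsto[w,w^g]$ with $g\in T_j$.
- $\mathcal W_j$ consists of the words of length at most $\log\lambda$ in $T_j\cup\{h,w\}$, for $h\in\mathcal T_j$ and $w\in\mathcal S_j$.

For large $j$ we have $|\mathcal W_j|\le\lambda^9$. Its elements are words of length polynomial in $\lambda$ in tiny maps, so they are tiny on $B_{1.8}$. For elements of $\mathcal W_j$, consider the functions
$$|V_w|^2,\qquad{\det}_{\mathbb R}(V_{w_1},\dots,V_{w_4}),\qquad|\phi_{a,w}|^2,\quad\text{where }\ \phi_{a,w}(z)=\int_{[z,w(z)]}\iota_{V_a}\Omega .$$
There are at most $\lambda^{37}$ of them. By Lemma 2.1 and Borel–Cantelli, almost every $x\in B_1$ satisfies the following for all large $j$.

> **(T)** Each of these functions is either smaller than $\exp(-\lambda^{10})$ on $B_{5/4}$, or varies by a factor at most $2$ on $B(x,\lambda^{-100})$. Also, $|V_u(x)|\ge\exp(-\lambda^4)$ for every $u\in\mathcal S_j$ with $\ell(u)\le\lambda^3$.

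Fix such an $x$, a sequence $j=j_n\to\infty$, and a sequence $h\in\mathcal T_j$. We use §4 with $\lambda=\lambda_j$ and $G=\langle T_j,h\rangle$. By Lemma 4.3, $\langle T_j\rangle$ is non-solvable.

Call $w\in\mathcal S_j$ *deep* if $s=|V_w(x)|$ lies between $\exp(-\lambda^4)$ and $\exp(-\lambda^2)$. Then $U_w=V_w/s$ is flat at $x$ by (T), and it is divergence-free. Let $\mathfrak d_w$ be the Lie algebra over $\Bbbk$ generated by the fields $g^*U_w$, $g\in G$.

This algebra is spanned by iterated brackets of the $g^*U_w$, which we call *monomials*. By (2.1), a monomial of degree $d$ equals $\pm V_a/s^d$ for some $a\in\mathcal W_j$. By (T), non-zero monomials, and non-zero determinants of four monomials, are flat at $x$.

**Step 2. There is a deep $w$ for which $\mathfrak d_w$ is non-solvable.**

Choose $i$ with $\ell(T_i)\ge\lambda^2$ and $\lambda_i\le\lambda^3$. An element $u\in T_i$ with $\ell(u)=\ell(T_i)$ is deep. Suppose that $\mathfrak d_u$ is solvable. Its last non-zero derived algebra is abelian, $G$-invariant, and spanned by monomials. Apply Lemma 4.2 to a non-zero such monomial $V_a/s^d$.

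We shall build a deep element whose transverse part is comparable to its full size, up to a moderate factor. Work in the coordinates $(\xi,\eta)$, on bidiscs of radii $r_k=r_0(1-k/\lambda)$, where $r_0$ is small and admissible. For a word $w$ in $T_j$, let $\tilde w$ be the same word in the maps $\tilde g$, and let $\bar w$ be its exact transverse part.

We construct $w_{k+1}=[w_k,w_k^{g_k}]$ with $g_k\in T_j$. On the $k$-th bidisc put
$$\sigma_k=\|\tilde w_k-\mathrm{id}\|,\qquad\tau_k=\|\bar w_k-\mathrm{id}\|,\qquad\epsilon_k=\|w_k-\tilde w_k\|.$$
In case (Aff), $\tau_k$ is a matrix norm. Let $\epsilon$ be a negligible bound for the differences $g-\tilde g$.

There is a moderate $M$, independent of $k$, with the following property. Suppose that $\epsilon_k\le\sigma_k\le M^{-4}$. In case (Fol), suppose also that $|\bar w_k-\mathrm{id}|\ge\tau_k/2$ everywhere on the disc. Then for a suitable $g_k$,
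$$\tau_k\le M\sigma_k,\qquad\sigma_{k+1}\le M\sigma_k\tau_k,\qquad\tau_{k+1}\ge\tau_k^2/M,\qquad\epsilon_{k+1}\le M(\sigma_k\epsilon_k+\sigma_k^2\epsilon).\tag{6.1}$$

To check this, note that in case (Aff) conjugation by $\Psi$ changes sizes by a fixed moderate factor. The first inequality is then clear, and the fourth follows from (2.1).

For the second, $[\tilde w,\tilde w^{\tilde g}]-\mathrm{id}$ depends holomorphically on the data of $\tilde w$: the pair $(p,q)$, or the affine coefficients. It vanishes to second order at $\tilde w=\mathrm{id}$. It also vanishes whenever $\bar w=\mathrm{id}$, since shears, or translations, commute. Cauchy's estimates give the bound.

For the third, consider the transverse fields $\alpha$ with $1/2\le|\alpha|\le1$, on the disc of radius $3r_0/4$ in case (Fol). Take the infimum over these $\alpha$ of
$$\max_{g\in T_j}\|[\alpha,\bar g^*\alpha]\|,$$
where in case (Fol) the norm is taken on the disc of radius $r_0/2$. This infimum is not negligible. Otherwise near-minimizers would satisfy the hypothesis of (M), and $\langle T_j\rangle$ would be solvable. Now apply the commutator expansion to $\bar w_k$.

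To start the construction, take the least $i\ge j$ with $\ell(T_i)\ge10(\lambda+\log M)$. Then $\lambda_i=\lambda^{1+o(1)}$, so $\langle T_i\rangle$ is non-solvable modulo negligible errors. The elements of $T_i$ are words of length at most $\lambda$ in $T_j$, so $w-\tilde w$ is negligible for $w\in T_i$. These elements cannot all have negligible transverse part, since they would then commute. So we can choose $w_0\in T_i$ with $\tau_0$ non-negligible, $\epsilon_0$ negligible, and $\sigma_0\le e^{-\lambda}M^{-4}$.

Put $D_k=\sigma_k/\tau_k$ and $e_k=\epsilon_k/\tau_k$. From (6.1) we obtain
$$M^2\sigma_k\le(M^2\sigma_0)^{2^k},\qquad\tau_k\ge(\tau_0/M)^{2^k},\qquad D_k\le M^{2k}D_0,\qquad e_{k+1}\le M^2(D_ke_k+D_k^2\epsilon).$$
For $k\le k_*:=\lceil\log_2\lambda\rceil+1$, it follows that $D_k$ is moderate and $e_k$ is negligible, uniformly in $k$. Also $\tau_k\ge\exp(-\lambda^{2+o(1)})$.

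The extra hypothesis in case (Fol) holds at each stage, including $k=0$. Indeed, $\phi_{a,w_k}/|V_a(x)|$ equals $\xi\circ w_k-\xi$ up to a negligible multiple of $\sigma_k$. So it equals $(\bar w_k-\mathrm{id})\circ\xi$ up to a negligible multiple of $\tau_k$. By (T), its modulus varies by a factor at most $\sqrt2$.

Thus the induction reaches $w=w_{k_*}\in\mathcal S_j$. By these bounds and (T), $w$ is deep. The field $U_w$ preserves the structure of Lemma 4.2, and its transverse part is non-zero because $D_{k_*}$ is moderate. The transverse image of $\mathfrak d_w$ is therefore a non-zero $\bar G$-invariant Lie algebra. If it were solvable, (M) would apply to an element of its last non-zero derived algebra, and $G$ would be solvable. So $\mathfrak d_w$ is non-solvable.

**Step 3. Non-mobile points.** Say that $x$ is *mobile at stage $j$* if there are four fields $V_{\gamma_i}/s_i$ such that:

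- $s_i\le\exp(-\lambda_j^{1.9})$;
- they are bounded by $1$ on $B(x,\exp(-\lambda_j^{1.1}))$;
- their determinant at $x$ has modulus at least $\exp(-\lambda_j^{1.1})$.

Since $\lambda_{j+1}\le\lambda_j^{1+o(1)}$, a point that is mobile at all large stages is mobile.

Suppose that some typical $x$ is not mobile. Choose the sequence $j_n$ among the stages at which it fails. By Step 1, all determinants of four monomials of $\mathfrak d_w$ are negligible. By Step 2 and Lemma 4.4(a), $\mathfrak d_w$ is simple of dimension three.

By Lemmas 4.1(c) and 4.4(b), $\mathfrak d_w$ contains the logarithms of $h$ and of the elements of $T_j$. The latter generate $\mathfrak d_w$ by Lemma 4.1(d), since its proper subalgebras are solvable. As $h$ was arbitrary, we conclude that along this sequence *the logarithms of all elements of $\mathcal T_j$ lie in one three-dimensional simple algebra*. By unique continuation, this holds on $B_{1.7}$.

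**Step 4. From a sequence of scales to all scales.** Let $\mathcal H$ be the real Hilbert space of square-integrable holomorphic fields on $B_{3/2}$. Let $F_j\subset\mathcal H$ consist of the logarithms of the elements of $\mathcal T_j$, together with the brackets of length at most four of the logarithms of the elements of $T_j$. Here we truncate logarithms at order $\lceil\lambda_j^{20}\rceil$. Put
$$d_j=\max_{Y_i\in F_j}\|Y_1\wedge\dots\wedge Y_4\|.$$

*Claim.* Let $j=j_n\to\infty$ be any sequence along which $d_j$ is negligible, with $\lambda=\lambda_j$. Then $F_j$ spans a three-dimensional simple algebra $\mathfrak g$. This algebra is invariant under $T_0\cup\dots\cup T_j$, and it contains $F_i$ whenever $\lambda^{1/10}\le\lambda_i\le\lambda$.

The span of $F_j$ has dimension at most three. So the filtration by bracket length stabilizes, and the brackets in $F_j$ span the algebra generated by $\log T_j$. This algebra is non-solvable by Lemma 4.1(d). It is therefore simple of dimension three and equal to the span of $F_j$.

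For $g\in T_0\cup\dots\cup T_j$ and $u\in T_j$ we have $g^*\log u=\log u^g\in\mathfrak g$. So $g^*\mathfrak g=\mathfrak g$. In the stated range the elements of $T_i$ are tiny, so their logarithms lie in $\mathfrak g$ by Lemmas 4.1(c) and 4.4(b). Invariance now gives $F_i\subset\mathfrak g$, which proves the claim.

Let $I=\{j:d_j\le\exp(-\lambda_j^2)\}$. Step 3 and the claim show that $I$ is unbounded. The claim holds along every sequence, so for all large $j\in I$ we have
$$\|Y_1\wedge\dots\wedge Y_4\|\le e^{-\lambda_j}\quad\text{for }Y_1,\dots,Y_4\in\bigcup_{\lambda_j^{1/10}\le\lambda_i\le\lambda_j}F_i.\tag{6.2}$$
In particular, $i\in I$ whenever $\lambda_j^{1/10}\le\lambda_i\le\lambda_j^{1/2}$ for some large $j\in I$.

It follows that every large $i$ belongs to $I$. Indeed, take the least $j\in I$ with $\lambda_j\ge\lambda_i^2$. If $\lambda_j>\lambda_i^{10}$, an index $j'$ with $\lambda_j^{1/3}\le\lambda_{j'}\le\lambda_j^{1/2}$ contradicts minimality. So $\lambda_j\le\lambda_i^{10}$, and $i\in I$.

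**Step 5. The limit algebra.** Let $\mathfrak s_i\subset\mathcal H$ be spanned by a triple in $F_i$ of maximal volume. By the claim, this volume is at least $\exp(-\lambda_i^{1.1})$ for large $i$. Apply (6.2) with $\lambda_i^3\le\lambda_j\le\lambda_i^4$. It gives
$$\mathrm{dist}(\mathfrak s_i,\mathfrak s_{i+1})\le\exp(-\lambda_i^2)$$
in the Grassmannian of $\mathcal H$.

So $\mathfrak s_i$ converges to a three-dimensional real space $\mathfrak s$, and $\mathfrak g=\Bbbk\mathfrak s$ along every sequence. A constant negligible error is zero. Hence $\mathfrak s$ is exactly a simple Lie algebra, and it is exactly invariant under every $T_i$.

Let $\mathfrak s'\subset\mathfrak s$ be the subspace of fields that are uniform limits of $V_{\gamma_n}/s_n$, with $s_n\to0$, on a neighbourhood of $\overline{B_1}$. Take $u\in T_j$ with $\ell(u)\le\lambda_j$. Then $\log u$ is negligibly close to a non-negligible $Y_j\in\mathfrak s$. Exponentiating gives $V_u=Y_j+o(\|Y_j\|)$ on $B_{5/4}$. So $\mathfrak s'\ne0$.

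The space $\mathfrak s'$ is invariant under $T_j$ for large $j$. If it were a proper subspace, $\langle T_j\rangle$ would act on $\mathfrak g$ through a solvable group, contradicting Lemma 4.1(d). Hence $\mathfrak s'=\mathfrak s$. ∎

## 7. Mobile points force smoothness

By a *structure* we mean a section of a bundle associated with the frame bundle through a smooth action of $\mathrm{GL}_2(\mathbb C)$ on a manifold. Examples are functions, Hermitian metrics, line fields, pairs of distinct lines, and normed line fields. The next proof uses successive approximation, as in the Solovay–Kitaev theorem.

**Proposition 7.1.** *Suppose that the mobile points of an invariant measurable set $A$ have positive outer measure. Then there is a non-empty invariant open set $W$, contained in $A$ up to a null set, with the following properties. The measure $\mathrm{vol}|_W$ is ergodic, and every invariant measurable structure on $W$ agrees almost everywhere with a smooth one.*

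*Proof.* Fix a mobile point $x$, a number $K\ge10$, and a small $r$.

*One step.* Compose the flows of the four fields $Y_i$ for times $t_i$, obtaining a map $\theta(t,z)$. It is holomorphic for complex $|t_i|\le r/20$. Apply the quantitative inverse function theorem to the complexification of the real map $t\mapsto\theta(t,x)$. We get an inverse $t(y)$ on a complex ball of radius $cr^3$, with $|t(y)|\le C|y-x|/r$.

Put $J_r(y)=D_z\theta(t(y),x)$. On $B(x,r^4)$, the derivatives of $J_r$ of order $d$ are $O(r^{-4d})$. Replace each flow by the power $\gamma_i^{\lfloor t_i/s_i\rfloor}$. The usual error estimate for Euler's method gives, for each $y\in B(x,r^4)$, an element $\gamma\in\Gamma$ with
$$|V_\gamma|\le Cr^3\text{ on }B(x,r/2),\qquad|\gamma(x)-y|\le Cr^K,\qquad|D\gamma(x)-J_r(y)|\le Cr^{K-1}.\tag{7.1}$$

*Iteration.* Replace $y$ by $\gamma^{-1}(y)$ and repeat, now with exponent $10$, at the radii $r_1=r^{K/5}$ and $r_{k+1}=r_k^2$. The products $g_k$ of the elements obtained satisfy, for $k\geq1$,
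$$|g_k^{-1}(y)-x|\le Cr_k^{10},\qquad Dg_k=J_r(y)+O(r^{K/5})\ \text{ on }B(x,r_k/4).\tag{7.2}$$
In particular they are uniformly bi-Lipschitz there, and $g_k(B(x,r_k/4))\supset B(y,r_k/10)$.

Let $\sigma$ be an invariant measurable structure that is approximately continuous at $x$. At every point $y\in B(x,r^4)$ of approximate continuity, (7.2) gives
$$\sigma(y)=J_r(y)\cdot\sigma(x)+O(r^{K/5}).\tag{7.3}$$
If $\sigma$ is a function, it gives $\sigma(y)=\sigma(x)$.

*Smoothness.* Fix a radius $r_0=r_0(x)$ at which the construction works with $K=10$. Let $y\in B(x,r_0^4)$ and let $\rho$ be small. Choose $k$ with $r_{k+1}<4\rho\le r_k$. Then $g_k$ is uniformly bi-Lipschitz on $B(x,\rho)$, and $|g_k^{-1}(y)-x|\le C\rho^5$.

Use $g_k$ to transport (7.3), taken at radius $\rho$ with $K=20d$. On $B(y,\rho^4/10)$, the structure $\sigma$ is then within $O(\rho^{4d})$ of a smooth one whose derivatives of order $d$ are $O(\rho^{-4d})$. Take $d$-th finite differences with step $|h|=\rho^8$. We obtain, almost everywhere and locally uniformly,
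$$|\Delta_h^d\sigma|\le C_d|h|^{d/2}.$$
This holds for every $d$. By the finite-difference characterization of Hölder spaces, $\sigma$ agrees almost everywhere with a smooth structure on the part of $B(x,r_0^4)$ where it is defined.

Finally, choose a ball $O$ and a set $E\subset A\cap O$ of mobile points, of positive outer measure, such that $O\subset B(x,r_0(x)^4)$ for all $x\in E$. Every measurable structure is approximately continuous at some point of $E$. So $W=\Gamma O$ has the stated properties. ∎

## 8. Entire curves

We use the following facts about a loxodromic automorphism $f$ of dynamical degree $d>1$; see [C2]. There are positive closed $(1,1)$-currents $\Theta_f^\pm$ with continuous potentials, with $(f^{\pm1})^*\Theta_f^\pm=d\,\Theta_f^\pm$ and $[\Theta_f^+]\cdot[\Theta_f^-]=1$. Their classes are nef and isotropic, and lie in the real Néron–Severi group. Each is the only positive closed current in its class. For a smooth closed $(1,1)$-form $\alpha$,
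$$d^{-n}f^{n*}\alpha\to([\alpha]\cdot[\Theta_f^-])\,\Theta_f^+,$$
with uniform convergence of local potentials.

Fix $f_1,f_2,f_3\in\Gamma$ whose six classes are pairwise non-proportional. The next lemma is a version of an argument of Dinh and Sibony.

**Lemma 8.1.** *There is a proper algebraic subset $Z\subset X$ such that at most one of these six currents vanishes along any given non-constant entire curve not contained in $Z$.*

*Proof.* The sum $\Theta$ of two of the currents has a big and nef class. By Kodaira's lemma, $\Theta+dd^cu=\kappa+[E]$, where $\kappa$ is Kähler and $E$ is an effective real divisor. The function $u$ is bounded above.

Let $\varphi$ be an entire curve not contained in $E$, with $\varphi^*\Theta=0$. Then $u\circ\varphi$ is subharmonic and bounded above, hence constant. So $\varphi^*\kappa=0$, and $\varphi$ is constant. Take for $Z$ the union of the divisors $E$. ∎

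A *box* is a family of disjoint holomorphic graphs $D_s=\{z_2=\varphi_s(z_1)\}$ in a coordinate bidisc of $X$. Here $\varphi_s(0)=s$, and $s$ ranges over a compact set $\Sigma$ of positive area.

By Słodkowski's theorem [Sl], this holomorphic motion extends to all $s\in\mathbb C$. The maps $s\mapsto\varphi_s(z_1)$ are quasiconformal. So they are locally bi-Hölder and preserve null sets in both directions.

The projection to the parameter $s$ is locally quasiregular on any holomorphic curve. For smooth motions this follows by differentiating $z_2=\varphi_s(z_1)$, and the general case follows by mollifying the Beltrami coefficients. In particular, the projection sends null subsets of the curve to null sets.

**Lemma 8.2.** *Suppose that $\Theta_f^-|_{D_s}\ne0$ for every graph of a box. Let $D$ be an embedded disc with $\Theta_f^+|_D\ne0$, and let $N\subset D$ be a null set. Then for large $n$, the set $f^n(D\setminus N)$ meets $D_s$ for a set of $s$ of positive area.*

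*Proof.* We follow the convergence argument of Bedford–Smillie. Choose a test function $\chi\ge0$ on $D$ with $c=\int_D\chi\,\Theta_f^+>0$. Put $R_n=d^{-n}f^n_*(\chi[D])$.

The masses of the $R_n$ are bounded. By Cauchy–Schwarz, $dR_n$ has mass $O(d^{-n/2})$, and $dd^cR_n$ has mass $O(d^{-n})$. So every limit is a positive closed current in the class $c[\Theta_f^-]$. Hence $R_n\to c\,\Theta_f^-$.

The current $S=\int_\Sigma[D_s]\,ds$ has the potential $u=\int_\Sigma\log|z_2-\varphi_s(z_1)|\,ds$. This is continuous, by the bi-Hölder property. For a suitable test function $\psi\ge0$,
$$\int\psi\,S\wedge R_n=\langle dd^c(\psi R_n),u\rangle\longrightarrow c\int\psi\,S\wedge\Theta_f^->0.$$
So $f^n(D)$ meets a set of graphs of positive area. The graphs meeting $f^n(N)$ form a null set. ∎

## 9. Proof of Theorem B

Let $A$ be an invariant set carrying an equivariant family $(m_x)$, maximal up to null sets. Suppose that $\mathrm{vol}(A)>0$. By Lemma 3.1, almost every point of $A$ is the centre of arbitrarily small commutator balls.

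We use the following fact twice. *A group of isometries of a connected Riemannian manifold that preserves a non-zero finite measure has compact closure.* Indeed, the isometry group acts properly. Otherwise a compact set of positive measure would have infinitely many disjoint translates.

### 9.1. The mobile points of $A$ form a null set

Suppose not, and take $W$ from Proposition 7.1. A probability measure on $\mathbb P^1$ has either a conformal barycentre [DE], or one or two atoms of mass at least $1/2$. Together with $\Omega$, a barycentre determines a Hermitian metric. So $W$ carries a smooth invariant Hermitian metric, line field, or pair of distinct lines.

**A metric.** The set $W$ has finitely many components, by ergodicity and finiteness of the volume. The stabilizer of a component has compact closure and a dense orbit. So that component is compact, and $W=X$. Then $\Gamma$ has bounded action on cohomology, a contradiction. By Proposition 7.1, there is no measurable invariant metric on $W$ either.

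**A line field $E$.** Consider the invariant tensor
$$\beta(v,e)=\Omega(e,\bar\partial_{\bar v}e),$$
where $e$ is a local section of $E$. It is antilinear in $v$ and quadratic in $e$.

Suppose that $\beta(e,e)$ is non-zero somewhere, and hence almost everywhere. Then $|\beta(e,e)|^{1/3}$ is a norm on $E$, and $\ker\beta(\cdot,e)$ is a complement to $E$. With $\Omega$, these give an invariant metric, which is impossible. So $\beta(e,e)=0$. This means that $E$ is tangent to a smooth foliation of $W$ by holomorphic curves.

*Every leaf not contained in $Z$ is hyperbolic.* Otherwise, by Lemma 8.1, there is an $f$ for which both currents $\Theta_f^\pm$ are non-zero on that leaf. By continuity of potentials, there is a box of plaques on which $\Theta_f^-\ne0$. Lemma 8.2 then shows that a single leaf meets uncountably many plaques of this box, which is impossible.

The leafwise Poincaré metric of curvature $-1$ is a measurable invariant norm on $E$. So it agrees with a smooth norm on almost every leaf.

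In a chart, write the plaques as $z_2=\varphi(z_1,t)$ with $\varphi(0,t)=t$, and write the metric as $e^\rho|dz_1|^2$. Up to a constant factor,
$$\mathrm{vol}=e^{-\psi}\,dA_{\mathrm{hyp}}\,dA(t),\qquad\psi=\rho-\log\big(|\varphi_t|^2-|\varphi_{\bar t}|^2\big).$$
The functions $\varphi_t$ and $\varphi_{\bar t}$ are holomorphic in $z_1$. So $-\log(|\varphi_t|^2-|\varphi_{\bar t}|^2)$ is subharmonic on leaves. The hyperbolic Laplacian of $\rho$ is $2$. Therefore
$$\Delta\psi\ge2.$$

The function $\psi$ is intrinsic up to a function that is constant on plaques. So its leafwise gradient $\nabla\psi$ is an invariant smooth vector field on $W$. By ergodicity, its length and its divergence are constant. Its flow is complete on almost every leaf. Since the volume is finite, the divergence vanishes:
$$\Delta\psi-|\nabla\psi|^2=0.$$
Thus $e^{-\psi}$ is a positive harmonic function on the universal cover of almost every leaf. Harnack's inequality on the hyperbolic plane gives $|\nabla\psi|\le1$. So $\Delta\psi\le1$, a contradiction.

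**A pair of lines.** Choose local sections $e_1,e_2$ of the two lines with $\Omega(e_1,e_2)=1$. Replacing them by $te_1,t^{-1}e_2$ multiplies each number $|\Omega(e_i,\bar\partial_{\bar e_k}e_i)|$ by $|t|^{\pm1}$ or $|t|^{\pm3}$. So each non-zero such number selects a metric, and the sum of these metrics is invariant. Hence they all vanish, and both line fields are holomorphic.

Take local first integrals $\xi,\eta$, and write $\Omega=e^F d\xi\wedge d\eta$. The function $\kappa=e^{-F}F_{\xi\eta}$ depends only on the ordering of the two lines, and changes sign with it. By ergodicity, $\kappa^2$ is constant. If it is non-zero, it selects an ordering, and hence an invariant line field. This was excluded.

So $\kappa=0$, and we may arrange that $\Omega=d\xi\wedge d\eta$. Elements close to the identity on a small ball then have the form $(\alpha\xi+\beta,\ \alpha^{-1}\eta+\beta')$. The non-commuting elements $a,b$ given by Lemma 3.1 therefore satisfy $[[a,b],[a,b]^a]=1$. This is impossible in a free group.

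### 9.2. Excluding the simple algebra

Let $\bar A$ be the support of $\mathrm{vol}|_A$. By §9.1 and Proposition 6.1, every commutator ball $U$ meeting $\bar A$ carries a three-dimensional simple algebra $\mathfrak s_U$. Moreover,
$$\mathfrak c_p=\mathfrak s_U\qquad\text{for all }p\in U\cap\bar A.\tag{9.1}$$
Otherwise Lemma 4.4(a) would give four elements of $\mathfrak c_p$ whose real determinant is not identically zero. Almost every point near $p$ would then be mobile.

Let $\pi:\mathcal X\to X$ be the étalé space of germs of three-dimensional simple real algebras of divergence-free holomorphic fields. It is Hausdorff, its components are complex surfaces, and $\Gamma$ acts on it. The section $p\mapsto\mathfrak c_p$ lifts $\mathrm{vol}|_A$ to a finite invariant measure on $\mathcal X$.

Fix $U$ as above, and write $\mathfrak s=\mathfrak s_U$. Let $\mathcal X_0$ be the component containing the corresponding lift of $U$. It has positive measure, so its stabilizer $\Gamma_0$ has finite index.

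**There is no monodromy.** Take $p\in U\cap\bar A$ and $Y=\lim V_{\gamma_n}/s_n\in\mathfrak s$. By (9.1), $\gamma_n$ normalizes $\mathfrak s$ for large $n$. It induces the same automorphism of $\mathfrak s$ as $\exp Y_n$, for some $Y_n\to0$ in $\mathfrak s$.

So $\exp(-Y_n)\gamma_n$ preserves the functions $\Omega(Y',Y'')$, for $Y',Y''\in\mathfrak s$. The Hamiltonian fields of these functions span $\mathfrak s$, so the functions include local coordinates at a generic point. Hence $\gamma_n=\exp Y_n$ near $p$ for large $n$, and $Y_n/s_n\to Y$.

Along any fixed path in $\mathcal X_0$, the identity $\gamma_n=\exp Y_n$ continues analytically once $n$ is large. Since $\gamma_n$ is single-valued, so are $Y_n$ and $Y$. Thus $\mathfrak s$ is an algebra of global vector fields on $\mathcal X_0$. The same argument shows that
$$\text{each germ }y\in\mathcal X_0\text{ is contained in }\mathfrak c_{\pi(y)}.\tag{9.2}$$

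**The group $\Gamma_0$ has compact closure.** Consider the equivariant holomorphic moment map
$$m:\mathcal X_0\to\Lambda^2\mathfrak s^*\otimes\mathbb C,\qquad m(y)(Y,Y')=\Omega_y(Y,Y').$$
Its three components are linearly independent, because $\mathfrak s\otimes\mathbb C$ is simple and so acts faithfully. The image under $m$ of our finite invariant measure therefore gives no mass to hyperplanes.

A linear group preserving such a measure is bounded. So $\Gamma_0$ preserves an inner product on $\mathfrak s$. For an orthonormal basis $(Y_i)$, the tensor $\sum Y_i\otimes\bar Y_i$ defines an invariant Hermitian metric on the connected open set $\mathcal X^*=\{m\ne0\}$. Hence the closure $G$ of $\Gamma_0$ in the isometry group of $\mathcal X^*$ is compact.

Each point of $\mathcal X^*$ has a relatively compact invariant neighbourhood. On its projectivized tangent bundle, take the volume times the fibrewise spherical measure. Push this measure to $\mathbb P(TX)$ and average over $\Gamma/\Gamma_0$. The maximality of $A$ gives
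$$\pi(\mathcal X^*)\subset\bar A.\tag{9.3}$$

**The function $|m|$ attains its supremum.** Choose $y_n\in\mathcal X^*$ with $|m(y_n)|\to\sup|m|\in(0,\infty]$. Each orbit $Gy_n$ carries an invariant probability measure, which the metric lifts to the projectivized tangent bundle. Push these measures to $\mathbb P(TX)$ and take a weak limit. The limit is $\Gamma_0$-invariant.

Apply Lemma 3.1 to its average over $\Gamma/\Gamma_0$. We obtain a point $p$, in the support of the projection of the limit, that is the centre of a commutator ball $U'$. Moving $y_n$ within its $G$-orbit does not change $|m(y_n)|$, so we may assume that $\pi(y_n)\to p$.

By (9.1), (9.2) and (9.3), $y_n$ is the germ of $\mathfrak s_{U'}$ at $\pi(y_n)$ for large $n$. So $y_n$ converges in $\mathcal X_0$ to the germ of $\mathfrak s_{U'}$ at $p$.

Thus $|m|$ attains its maximum on $\mathcal X_0$. By the maximum principle $m$ is constant, which contradicts the independence of its components. This proves Theorem B. ∎

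## 10. Proof of Theorem A

We use Ledrappier's invariance principle [Le]; see also [CD3, §7.1]. If the two exponents of a stationary measure coincide, then the conditional measures of any stationary lift to $\mathbb P(TX)$ are equivariant. Such lifts always exist.

Apply this to the invariant set on which the exponents of $\mathrm{vol}$ vanish. By Theorem B, that set is null. So for every $\nu$ as in Theorem A, the exponents are non-zero almost everywhere.

### 10.1. Ergodicity

Let $\nu$ be uniform on the free generators and their inverses. Suppose that $A$ is invariant and $0<\mathrm{vol}(A)<1$. Fix a typical itinerary $\omega$. There is a conull set $X'$ such that every $x\in X'$ has the following two properties.

- The empirical measures of $(f^n_\omega x)$ converge to the ergodic component of $\mathrm{vol}$ at $x$, and this component gives $A$ the mass $1_A(x)$.
- The Pesin stable manifold $W^s_\omega(x)$ is an injectively immersed copy of $\mathbb C$, depending measurably on $x$ [CD1, §7].

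Stable manifolds for $\omega$ are equal or disjoint. Two points of $X'$ on the same stable manifold have the same limiting empirical measure. So they lie both in $A$ or both outside $A$.

By Lemma 8.1, almost every stable manifold annihilates at most one of the six currents. Hence there is $f\in\{f_1,f_2,f_3\}$ such that:

- $\Theta_f^+|_{W^s_\omega(x)}\ne0$ for $x$ in a subset of $A\cap X'$ of positive volume;
- $\Theta_f^-|_{W^s_\omega(x)}\ne0$ for $x$ in a subset of $X'\setminus A$ of positive volume.

Each subset gives a box, as follows. Parametrize the stable manifolds with $0$ mapping to $x$. Restrict to a compact subset of positive volume on which the current is non-zero on a disc of fixed radius $R$, and on which the parametrizations are uniformly close to one of them on a larger disc. In a tubular neighbourhood of that embedded disc, the stable manifolds give graphs that are equal or disjoint. Their union has positive volume, so their parameter set has positive area.

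The set $X''=\bigcap_{\gamma\in\Gamma}\gamma X'$ is conull. By absolute continuity and Fubini's theorem, the first box has a graph $D$ almost all of whose points lie in $X''$. This graph contains a point of $A\cap X'$. So $D\cap X''\subset A$, and
$$f^n(D\cap X'')\subset A\cap X'\quad\text{for all }n.$$

By Lemma 8.2, this set meets a graph of the second box for large $n$. That graph lies in the stable manifold of a point of $X'\setminus A$. This contradiction proves (1).

### 10.2. Exponents and the Fatou set

Return to an arbitrary non-elementary $\Gamma$ and a measure $\nu$ as in Theorem A. By (1) the exponents are constant, equal to $\pm\chi$ with $\chi>0$.

Let $\eta_x$ be the law of the stable direction $E^s_\omega(x)$. It satisfies
$$\eta_x=\int(D_xf)^{-1}_*\eta_{f(x)}\,d\nu(f).$$
Let $a(x)$ be the largest mass of an atom of $\eta_x$. Then $a(x)\le\int a(fx)\,d\nu(f)$. Integration forces equality, so $a$ is constant by ergodicity.

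If $a>0$, each $D_xf$ with $f\in\operatorname{supp}\nu$ maps the finite set of atoms of mass $a$ into the corresponding set at $f(x)$. It maps onto that set, by invariance of the volume. The uniform measures on these sets contradict Theorem B.

So $\eta_x$ has no atoms. Each fixed $v\ne0$ therefore lies almost surely outside the stable direction, and Oseledets' theorem gives (2).

Finally, suppose that $\Gamma$ is equicontinuous on a non-empty open set. By Cauchy's estimates, the derivatives of all its elements are then locally uniformly bounded there. This contradicts (2), applied to a finitely generated non-elementary subgroup, and proves (3). ∎
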